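\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
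\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[A Heintze--Karcher inequality in rank one spaces]{A differential identity and the sharp Heintze--Karcher inequality in rank one symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Heintze--Karcher inequality in all the complex, quaternionic and octonionic hyperbolic and projective spaces. Geodesic balls are the only extremal domains, although their boundaries are not umbilical. The proof rests on a new differential identity for a quasilinear version of the torsion equation. As applications, we characterize geodesic balls by an overdetermined problem, and we show that, if a mean convex ball of a projective space is isoperimetric, then so is every smaller ball.
\end{abstract}

\keywords{Integral identities, Heintze--Karcher inequality, rank one symmetric spaces, rigidity results, isoperimetric problem}

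\maketitle

\section{Introduction}

Consider a bounded domain $\Om\subset\RR^N$ with smooth boundary $\Ga$, and the solution of $\De u=N$ in $\Om$, $u=0$ on $\Ga$. The $P$-function $P=\frac12|\na u|^2-u$ satisfies the differential identity
\begin{equation}
\label{euclid}
\dv\left\{\frac{\na u}{N}+\frac{\na P}{N(N-1)}\right\}=1+\frac{|\na^2u-I|^2}{N(N-1)}.
\end{equation}
Let $\nu$ be the exterior unit normal to $\Ga$ and $H$ the mean curvature, which for us is the \textit{sum} of the principal curvatures. The normal component of the field in braces is $2u_\nu/N-Hu_\nu^2/[N(N-1)]$. If $H>0$, we can maximize it with respect to $u_\nu$, and we get the \textit{Heintze--Karcher inequality}:
\begin{equation}
\label{hk-euclid}
|\Om|\le\frac{N-1}{N}\int_\Ga\frac{dS}{H}.
\end{equation}
The last term in \eqref{euclid} shows that only balls give equality. This is in essence the proof of Ros \cite{Ro}, based on Reilly's formula \cite{Re} (see also \cite{MP}). The other classical proof compares Jacobians along normal geodesics \cite{HK,MR}.

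Inequality \eqref{hk-euclid} is a basic tool for hypersurfaces with prescribed curvature, and sharp versions of it have been sought in many ambient spaces. They are known in space forms and in substatic warped products (\cite{HK,MR,Br,QX,HWZ,LWX}). In all of these results, the extremal hypersurfaces are umbilical.

After space forms, the most symmetric manifolds are the hyperbolic and projective spaces over the complex numbers, the quaternions and the octonions. Their geodesic spheres have two distinct principal curvatures. Here both classical proofs lose their sharpness, for the same reason. Each produces a term that is \textit{linear} in a partial trace of the second fundamental form. This term has no sign and is not controlled by $H$. In K\"ahler manifolds, X.~Wang \cite{Wa} obtained an inequality in which $H$ is replaced by the mean curvature of the Levi form. As far as we know, an inequality for $H$ that is sharp on geodesic balls was not available in any of these spaces.

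\medskip

In this paper, we prove it in all of them. From now on, $M$ is either $\KK P^n$ or $\KK H^n$, with $\KK\in\{\CC,\mathbb H,\mathbb O\}$ and $n\ge2$ ($n=2$ for $\mathbb O$). We set $\ve=1$ in the projective case and $\ve=-1$ in the hyperbolic case, and the sectional curvatures range between $\ve$ and $4\ve$. We also set
$$
N=\dim_\RR M,\qquad m=\dim_\RR\KK-1\in\{1,3,7\},\qquad p=N-1-m.
$$
We label a geodesic ball $B_r$ by $t=\tan r$ if $\ve=1$, and by $t=\tanh r$ if $\ve=-1$. Its boundary has mean curvature
$$
h(t)=\frac{N-1}{t}-\ve\,m\,t.
$$
Let $t_*=\sqrt{(N-1)/m}$ if $\ve=1$ and $t_*=1$ if $\ve=-1$, and put $H_*=h(t_*)$. Thus, $H_*=0$ in the projective case, while $H_*=p+2m$ is the mean curvature of horospheres in the hyperbolic case. The function $h$ decreases from $\infty$ to $H_*$ on $(0,t_*)$. Hence, we can define $\tau$ and $T$ by
$$
T(h(t))=\tau(t)=\frac{|B_r|}{|\pa B_r|}.
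$$

In view of the applications, we allow some singularities. A bounded open set $\Om\subset M$ with boundary $\Ga\ne\varnothing$ is \textit{admissible} if there is a closed set $\Ga_0\subset\Ga$ with $\mathcal H^{N-4}(\Ga_0)=0$ such that $\Ga\setminus\Ga_0$ is a smooth hypersurface of finite area, is dense in $\Ga$, and has $\Om$ locally on one side. Conditions and integrals on $\Ga$ refer to $\Ga\setminus\Ga_0$.

\begin{thm}[Sharp Heintze--Karcher inequality]
\label{thm:main}
Let $\Om\subset M$ be admissible, and suppose that $\inf_\Ga H>H_*$. Then
\begin{equation}
\label{hk}
|\Om|\le\int_\Ga T(H)\,dS.
\end{equation}
Equality holds if and only if every component of $\Om$ is a geodesic ball.
\end{thm}

For instance, in $\CC P^n$ and $\CC H^n$ we have $N=2n$, and \eqref{hk} becomes
$$
|\Om|\le\frac{N-1}{N}\int_\Ga\frac{2\,dS}{H+\sqrt{H^2+4\,\ve\,(N-1)}}.
$$
A first consequence carries over to $M$ two Euclidean symmetry results of \cite{MP}.

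\begin{cor}[Two rigidity results]
\label{cor:rigidity}
Let $\Om\subset M$ be a smooth bounded domain with $H>H_*$ on $\Ga$. Then $\Om$ is a geodesic ball in each of the following cases:
\begin{enumerate}[(i)]
\item $T(H)\le|\Om|/|\Ga|$ on $\Ga$;
\item the solution of $\De v=1$ in $\Om$, $v=0$ on $\Ga$, satisfies $v_\nu=T(H)$ on $\Ga$.
\end{enumerate}
\end{cor}

The second consequence concerns the isoperimetric problem. Let $I(v)$ be the least perimeter of a set of volume $v$, and $J(v)$ the perimeter of the geodesic ball of that volume. In projective spaces, the minimizers are conjectured to be balls up to some volume, and then tubes around projective subspaces (see \cite{Be} for $\CC P^n$). Balls are known to be minimizers for small volumes \cite{Na}. A general solution is announced in the preprint \cite{Me}, which we do not use.

\begin{thm}[Isoperimetric balls in projective spaces]
\label{thm:profile}
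Let $\ve=1$, and let $v_*$ be the volume of the ball with $t=t_*$. Then $J-I$ is non-decreasing on $(0,v_*]$.
\par
If the ball of volume $v_0\le v_*$ is isoperimetric, then geodesic balls are the only isoperimetric regions of each volume $v<v_0$.
\end{thm}

In the hyperbolic case, the equality $I=J$ is the Gromov--Ros conjecture (see \cite{Si}). It is proved in a recent preprint of Kalaj \cite{Ka}, which is the closest work to ours. That result involves no curvature and does not give \eqref{hk}. Conversely, we shall see that \eqref{hk} and the sharp Sobolev inequality at infinity imply it. We include this deduction to show the strength of \eqref{hk}; its conclusion is Kalaj's.

We do not prove the theorems of Alexandrov and Serrin in $M$. Their proofs by integral identities also need the Minkowski and Pohozaev formulas. These come from a non-isometric conformal vector field, which $M$ does not have.

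\medskip

The proof of Theorem \ref{thm:main} follows the $P$-function approach used in the work of Magnanini, Molinarolo and Poggesi \cite{MMP}, and one of its steps has an analogue there. They enlarge the vector field associated with the $P$-function, so that its divergence compares $u$ with a second solution. The flux then contains second derivatives that the boundary data do not control. They remove these by tangential calculus and an integration by parts on $\Ga$.

In $M$, the uncontrolled term appears inside $\Om$. We perform a tangential integration by parts on \textit{every level surface} of $u$, and we build it into the vector field. Lemma \ref{lem:tangential} provides a tangent field $Y$ whose divergence contains the unwanted partial trace. We compare each level surface, point by point, with the geodesic sphere labelled by $t=|\na u|$, and we add the multiple of $Y$ that cancels that trace.

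The other linear terms are absorbed by the choice of the equation for $u$, which becomes quasilinear. What remains is a quadratic form, and it turns out to be positive definite in every space $M$. Finally, we truncate $t$ for large gradients, so that no gradient bound is needed.

Section \ref{sec:prelim} contains the curvature formulas. The differential identity is derived in Section \ref{sec:identity}, and the equation for $u$ is solved in Section \ref{sec:dirichlet}. Theorem \ref{thm:main} and Corollary \ref{cor:rigidity} are proved in Section \ref{sec:main}. Section \ref{sec:iso} is devoted to the isoperimetric problem.

\section{Notations and curvature formulas}
\label{sec:prelim}

We use the following standard properties of $M$ (see \cite[Chapter 3]{Bes}, and use duality for $\ve=-1$). The curvature tensor $R$ is parallel, and the isometries act transitively on unit vectors. For a unit vector $\nu$, the operator $R(\cdot,\nu)\nu$ has eigenvalues $0$, $4\ve$, $\ve$, with multiplicities $1$, $m$, $p$. In particular, the Ricci curvature is the constant $\Ric=\ve\,(p+4m)$. The sum of the first two eigenspaces is the \textit{line} $\KK\nu$, and $\KK e=\KK\nu$ for every unit vector $e\in\KK\nu$.

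Let $\Pi_\xi$ be $|\xi|^2$ times the orthogonal projection onto $\KK\xi$. Then
\begin{equation}
\label{Pi}
3\,\Pi_\xi=\ve\,R(\cdot,\xi)\xi+4\,\xi\otimes\xi-|\xi|^2I.
\end{equation}
Hence, there is a parallel linear operator $\cL$ on symmetric endomorphisms such that $\cL(\xi\otimes\xi)=\Pi_\xi$. Given a unit vector $\nu$, we split a symmetric endomorphism $S$ into three orthogonal blocks:
$$
S_v=\Pi_\nu S\,\Pi_\nu,\qquad S_h=(I-\Pi_\nu)\,S\,(I-\Pi_\nu),\qquad S_x=S-S_v-S_h.
$$
We write $\xi\odot\eta=\xi\otimes\eta+\eta\otimes\xi$.

\begin{lem}
\label{lem:algebra}
The operator $\cL$ has the following properties.
\begin{enumerate}[(i)]
\item $\cL/(m+1)$ is an orthogonal projection that fixes $I$.
\item $\cL$ preserves the three blocks, and $\cL S_v=(\tr S_v)\,\Pi_\nu$. Also, $\cL(\nu\odot\eta)\,\nu=\eta$ if $\eta\perp\KK\nu$.
\item If $S\nu=0$ and $Y=(\cL S_x)\,\nu$, then $\lan\cL S_x,S_x\ran=2\,|Y|^2\le m\,|S_x|^2$.
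\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{Pi}, $\lan\Pi_\xi\eta,\eta\ran$ is symmetric in $\xi$ and $\eta$. Thus $\cL$ is self-adjoint, and the orthogonal complement of a line is a union of lines. Since $\Pi_e=\Pi_\nu$ for unit vectors $e\in\KK\nu$, we have $\cL\,\Pi_\nu=(m+1)\,\Pi_\nu$, so that $\cL^2=(m+1)\,\cL$. Finally, $\lan\cL I,\nu\otimes\nu\ran=\tr\Pi_\nu=m+1$ for every unit vector $\nu$.

(ii) By diagonalizing $S_v$ and $S_h$, we get the formula for $\cL S_v$ and the invariance of these two blocks. The third block is invariant by self-adjointness. For the last claim, we differentiate $\Pi_\xi\,\xi=|\xi|^2\xi$ at $\nu$ in the direction $\eta$.

(iii) Let $F=\cL S'$ be in the range of $\cL$. Then $\lan Fe,e\ran=\lan S',\Pi_e\ran$ is constant on the unit sphere of each line. Hence, the top eigenspace of $F$ contains a line. By repeating this argument in the orthogonal complement, we find that $F=\sum_i\lambda_i\Pi_{e_i}$ with mutually orthogonal lines $\KK e_i$. So $F^2$ is also in the range of $\cL$, and therefore \textit{$|Fe|$ is constant on the unit sphere of each line}.

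For $F=\cL S_x$, this gives $|F|^2=2\,(m+1)\,|Y|^2$, and the equality follows from (i). Next, let $\nu,e_1,\dots,e_m$ be an orthonormal basis of $\KK\nu$. Since $S\nu=0$, we can write $S_x=\sum_{i=1}^me_i\odot\eta_i$ with $\eta_i\perp\KK\nu$. We have $|\cL(e_i\odot\eta_i)\,\nu|=|\cL(e_i\odot\eta_i)\,e_i|=|\eta_i|$, by (ii). Thus, $2\,|Y|^2\le2m\sum_i|\eta_i|^2=m\,|S_x|^2$.
\end{proof}

Let $\Si$ be a hypersurface with unit normal $\nu$. Its shape operator $A=\na\nu$ is extended by $A\nu=0$, and $H=\tr A$. We associate with $\Si$ the tangent vector field
$$
Y=(\cL A_x)\,\nu=(\cL A)\,\nu-(\tr A_v)\,\nu.
$$
We denote by $A^t$ the operator that vanishes on $\nu$, equals $1/t-\ve t$ on $\KK\nu\cap\nu^\perp$, and equals $1/t$ on $(\KK\nu)^\perp$. This is the shape operator of the geodesic sphere labelled by $t$.

The next formula is our tool for integrating by parts. For $\KK=\CC$, it amounts to Yano's formula \cite{Yano} for the Reeb field of $\Si$.

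\begin{lem}[Tangential identity]
\label{lem:tangential}
On every smooth hypersurface $\Si$, it holds that $\dv_\Si Y=\cS(A)-\ve\,m\,p$, where $\cS$ is the quadratic form
$$
\cS(A)=\lan\cL A_h,A_h\ran-|A_h|^2-\tr A_h\,\tr A_v+2\,|(\cL A_x)\,\nu|^2-\tfrac12\,|A_x|^2.
$$
\end{lem}

\begin{proof}
Let $\de$ be the signed distance from $\Si$, and extend $\nu=\na\de$ and $A=\na^2\de$. We write $\simeq$ for equality up to a constant that depends only on $M$.

By \eqref{Pi}, $3\,\cL A$ is the sum of $4A-HI$ and $\ve\sum_{k,l}R_{iklj}\na_k\na_l\de$. The tensor $R$ is parallel and skew in $i,k$. So, by the Ricci identity, the divergence of the latter term is an isometry-invariant linear function of $\nu$. Since $\dv A=\na H+\Ric\,\nu$, we infer that $\lan\dv(\cL A),\nu\ran\simeq H_\nu$. The Riccati equation $\na_\nu A=-A^2-R(\cdot,\nu)\nu$ then gives
$$
\dv[(\cL A)\,\nu]\simeq\lan\cL A,A\ran-|A|^2.
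$$
As $\na_\nu\Pi_\nu=0$, the same equation also gives
$$
\dv[(\tr A_v)\,\nu]\simeq H\tr A_v-|A_v|^2-\tfrac12\,|A_x|^2.
$$
We subtract, and use that $\lan\cL A,A\ran=\lan\cL A_h,A_h\ran+(\tr A_v)^2+2\,|Y|^2$ by Lemma \ref{lem:algebra}. Since $\na_\nu\nu=0$, we obtain that $\dv_\Si Y=\dv Y\simeq\cS(A)$. On a geodesic sphere we have $Y=0$ and $\cS(A^t)=\ve\,m\,p$. This determines the constant.
\end{proof}

For $0<t<t_*$, we now define:
\begin{gather*}
\be(t)=\frac{-2\,\ve\,t^2}{N-1+\ve mt^2},\qquad
\mu(t)=\frac{2+m\,\be\,(1+\ve t^2)}{t},\\
\La(t)=|A^t|^2+\Ric=\frac{(1+\ve t^2)(N-1+\ve mt^2)}{t^2}>0.
\end{gather*}

\begin{cor}[Cancellation of the partial trace]
\label{cor:cancel}
At a point of $\Si$, take any $t\in(0,t_*)$, and set $C=A-A^t$ and $E=\tr C=H-h(t)$. Then
$$
|A|^2+\Ric+\be\,\dv_\Si Y=\La+\mu\,E+|C|^2+\be\,\cS(C).
$$
\end{cor}

\begin{proof}
We expand around $A^t$, using Lemmas \ref{lem:algebra} and \ref{lem:tangential}:
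\begin{align*}
|A|^2+\Ric&=\La+\frac2t\,E-2\,\ve\,t\,\tr C_v+|C|^2,\\
\dv_\Si Y&=\frac{m\,(1+\ve t^2)}{t}\,E-\frac{N-1+\ve mt^2}{t}\,\tr C_v+\cS(C).
\end{align*}
The terms with $\tr C_v$ cancel by the choice of $\be$.
\end{proof}

We close with some formulas for balls. Let a dot denote $d/dr=(1+\ve t^2)\,d/dt$. Then $\dot\tau=1-h\tau$, $\dot h=-\La$ and $\dot\La=-\mu\La$. The solution of the first equation that is bounded at $0$ is a polynomial in $t$. Indeed, one checks that $N\tau'(t)=\psi(\ve t^2)$, where
$$
\psi(\si)=1,\qquad \psi(\si)=1+\frac{6\,\si}{N+2},\qquad \psi(\si)=1+\si+\frac{\si^2}{3}+\frac{7\,\si^3}{165}
$$
for $m=1,3,7$, respectively. We set
$$
\ga(t)=-T'(h(t))=-\frac{\tau'(t)}{h'(t)}=\frac{t^2\,\psi(\ve t^2)}{N\,(N-1+\ve mt^2)}.
$$
The equation for $\tau$ and its derivative then read as
\begin{equation}
\label{balls}
\tau h+\ga\La=1,\qquad \dot\ga=\tau-\ga h+\mu\ga.
\end{equation}

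\section{The differential identity}
\label{sec:identity}

Fix $t_1\in(0,t_*)$ and set $s_1=t_1^2$. For $s>0$, which will stand for $|\na u|^2$, the functions $h,\tau,\be,\mu,\La,\ga$ are evaluated at
$$
t=\min\{\sqrt s,\,t_1\}.
$$
Let $g(s)=\ga(\sqrt s)$ for $s\le s_1$, and extend $g$ to a $C^1$ function that is affine for $s\ge s_1$. We set $q(s)=2s\,g'(s)/g(s)$.

\begin{lem}
\label{lem:numbers}
The function $g$ is positive and increasing. The pair $(\be,q)$ stays in a compact set on which $-1/m<\be<1$, $q>0$ and
\begin{equation}
\label{discriminant}
\be^2\,(q+1+m\be)^2<4\,q\left(\frac{2-\be}{m}+2\,\be\right).
\end{equation}
Moreover, $q\ge1$ if $\ve=1$.
\end{lem}

\begin{proof}
Set $b=m\be$, so that \eqref{discriminant} becomes
\begin{equation}
\label{disc2}
b^2\,(q+1+b)^2<4\,q\,[2m\,(1+b)-b].
\end{equation}
For $s\le s_1$, we have $q=2+b+2j$, where $j=\si\psi'(\si)/\psi(\si)$ and $\si=\ve s$. For $s>s_1$, $b$ is constant and $q$ lies between $q(s_1)$ and $2$. All the intervals for $q$ found below contain $2$, so it is enough to establish them for $s\le s_1$.

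(i) Let $\ve=1$. Then $-1<b\le0$ and $j\ge0$, so that $q\ge1$. We claim that $q<4$. If $m=1,3$, this follows from $j<1$. If $m=7$, we have $\si<15/7$ and $\psi\ge2\si$, and hence
$$
(j-1)\,\psi=\frac{\si^2}{3}+\frac{14\,\si^3}{165}-1\le\frac{17}{33}\,\si^2-1<\frac{7}{15}\,\si^2\le\frac{7\,\si\,\psi}{15+7\si}=-\frac b2\,\psi,
$$
which is the claim. Now, $q\ge1$ gives $|b|\,(q+1+b)\le q$, and the bracket in \eqref{disc2} is at least $1$. Thus, \eqref{disc2} follows from $q^2<4q$.

(ii) Let $\ve=-1$. Then $0\le\be<2/p\le1$. If $m=1$, then $j=0$. If $m=3$, then
$$
0\le-j=\frac{6s}{N+2-6s}\le\frac{6s}{N-1-3s}=b.
$$
If $m=7$ and $y=1-s$, then
$$
165\,\psi=48+76y+34y^2+7y^3\ge6\,(8+7y),\qquad 165\,s\,\psi'=(1-y)(76+68y+21y^2).
$$
The last quantity lies in $[0,76]$. Since $2+b=30/(8+7y)$, we get $2+b\ge q\ge14/[3\,(8+7y)]>3/10$. The resulting ranges are:
$$
\begin{array}{c|c|c|c}
m&\text{bound for }b&\text{range of }q&\text{\eqref{disc2} at that bound}\\ \hline
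1&1&[2,\,3]&(q+2)^2<12\,q\\
3&3/2&[1/2,\,7/2]&(q+5/2)^2<24\,q\\
7&7/4&[3/10,\,15/4]&(q+11/4)^2<48\,q
\end{array}
$$
The ratio of the left-hand side of \eqref{disc2} to its right-hand side increases with $b\ge0$, so it suffices to check the last column. Each inequality there holds at both ends of the range of $q$, and hence in between, by convexity.
\end{proof}

Since $t_1$ is arbitrary, $\ga$ is increasing on $(0,t_*)$. Therefore, \textit{$T$ is convex}.

Next, we define
$$
(G,K)=\begin{cases}
(g,\,0)&\text{if }\ve=-1,\\
\bigl(\ga,\,[1+m\be(t_1)]^{-1}\bigr)&\text{if }\ve=1,
\end{cases}
\qquad\quad \om=2g+K\,t^2\,G.
$$
Notice that $\ga\le G\le g$, with equalities for $s\le s_1$. Our substitute for $\De u=N$ is the equation
\begin{equation}
\label{pde}
\dv\bigl[a(|\na u|^2)\,\na u\bigr]=f(|\na u|^2),
\end{equation}
where
$$
\frac{a'}{a}=\frac{g'}{\om}-\frac1{2s},\quad a(0)=1,\qquad f=\frac{\sqrt s\,a}{\om}\,\bigl[\tau+(\om-g)\,h+\mu\,G\bigr].
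$$
The formulas of Section \ref{sec:prelim} show that $a$ and $f$ are smooth on $[0,s_1]$, and that $f(0)=N$.

Where $\na u\ne0$, we set $s=|\na u|^2$, $\nu=\na u/|\na u|$ and $w=\na_\nu\nu$. The quantities $A$, $H$, $Y$ are those of the level surface of $u$, and $C$, $E$ are as in Corollary \ref{cor:cancel}. Since $a\na u=\sqrt s\,a\,\nu$ and $\dv\nu=H$, equation \eqref{pde} can be written as
\begin{equation}
\label{pde2}
g_\nu+\om\,E=\tau-g\,h+\mu\,G.
\end{equation}

\begin{thm}[Differential identity]
\label{thm:identity}
Let $u$ be a $C^2$ solution of \eqref{pde} in an open set. Set $X=0$ where $\na u=0$, and
$$
X=\tau\,\nu+g\,(w-E\,\nu)+\be\,G\,Y
$$
elsewhere. Then $X$ is continuous, and its distributional divergence is locally bounded. It equals $1+\cD$ almost everywhere, where
\begin{align*}
\cD&=G\,\cQ+(G-\ga)\,\La+(g-G)\,\bigl(|A|^2+\Ric+E^2+q\,|w|^2\bigr),\\
\cQ&=|C|^2+\be\,\cS(C)+(1+Kt^2)\,E^2+q\,|w|^2+\kappa\,\lan w,Y\ran,
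\end{align*}
and $\kappa=2s\,(\be G)'/G-\be$, the derivative being taken in $s$.
\end{thm}

\begin{proof}
For a smooth function $u$, away from its critical points, the Ricci identity and the tangency of $Y$ give
\begin{equation}
\label{two-div}
\dv(w-H\nu)=|A|^2-H^2+\Ric,\qquad \dv Y=\dv_\Si Y-\lan w,Y\ran.
\end{equation}
By a direct computation and Lemma \ref{lem:algebra} (ii), we also have
\begin{align*}
W_1:=s\,(w-H\nu)&=\na^2u\,\na u-\De u\,\na u,\\
W_2:=s^2\,Y&=(sI-\Pi_{\na u})\,(\cL\na^2u-\na^2u)\,\na u.
\end{align*}
The divergences of $W_1$ and $W_2$ are polynomials in the derivatives of $u$. By \eqref{two-div} and Lemma \ref{lem:tangential}, they involve no third derivatives. By approximation, they keep the same expressions, in the sense of distributions, when $u$ is only $C^2$. Now,
$$
X=\frac{\tau+gh}{\sqrt s}\,\na u+\frac gs\,W_1+\frac{\be\,G}{s^2}\,W_2,
$$
and the three coefficients are locally Lipschitz functions of $s\in[0,\infty)$. This proves the regularity claims.

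At a critical point, \eqref{pde} gives $\De u=N$, while $\na^2u=0$ almost everywhere on the critical set. Hence, that set is negligible. Also, $\na s=0$ almost everywhere on $\{s=s_1\}$, so either one-sided derivative in $s$ can be used there.

We have $\na(\tau+gh)=h\,\na g$, and the tangential part of $\na s$ is $2s\,w$. Thus, \eqref{two-div} yields
\begin{multline*}
\dv X=\tau h+(\tau-gh-g_\nu)\,E-g\,E^2+g\,\bigl(|A|^2+\Ric+q\,|w|^2\bigr)\\
+\be\,G\,\dv_\Si Y+\kappa\,G\,\lan w,Y\ran.
\end{multline*}
We split $g=G+(g-G)$ in the fourth summand and apply Corollary \ref{cor:cancel}. The coefficient of $E$ becomes $\tau-gh+\mu G-g_\nu$, which equals $\om E$ by \eqref{pde2}. Since $\tau h=1-\ga\La$ and $\om-g=g+Kt^2G$, the identity follows.
\end{proof}

\begin{lem}[Positivity of the deficit]
\label{lem:positive}
There is a constant $c>0$, depending only on $M$ and $t_1$, such that
$$
\cD\ge c\,\bigl[\,G\,|C|^2+g\,(E^2+|w|^2)+g-\ga\,\bigr].
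$$
\end{lem}

\begin{proof}
We have $\La>0$, and $g\ne G$ only if $\Ric>0$. So it is enough to bound $\cQ$ from below by $c\,(|C|^2+E^2+|w|^2)$. Since $C_x=A_x$, we can write $\cQ=\cQ_1+\cQ_2+\cQ_3$, with
\begin{align*}
\cQ_1&=(1-\be)\,|C_h|^2+\be\,\lan\cL C_h,C_h\ran,\\
\cQ_2&=|C_v|^2+(1+Kt^2)\,E^2-\be\,(E-\tr C_v)\,\tr C_v,\\
\cQ_3&=(1-\be/2)\,|C_x|^2+2\,\be\,|Y|^2+\kappa\,\lan w,Y\ran+q\,|w|^2.
\end{align*}
By Lemma \ref{lem:algebra} (i), $\cQ_1\ge\min\{1-\be,1+m\be\}\,|C_h|^2\ge c\,|C_h|^2$.

If $\ve=-1$, then $0\le\be<1$, and hence $\cQ_2\ge|C_v|^2+\frac34E^2$. If $\ve=1$, we use that $(\tr C_v)^2\le m\,|C_v|^2$, $1+m\be\ge1/K$ and $m\be^2\le|\be|\le t^2$. These give
$$
\cQ_2\ge\frac{|C_v|^2}{K}-t\,|E|\,|C_v|+(1+Kt^2)\,E^2\ge\frac{|C_v|^2}{2K}+E^2.
$$

Finally, $\kappa=\be\,(q+1+m\be)$ for $s<s_1$. For $s>s_1$, we have $\kappa=\be\,(q-1)$ if $\ve=-1$, and $\kappa=-\be$ if $\ve=1$. In all cases, $|\kappa|\le|\be|\,(q+1+m\be)$. Since $|C_x|^2\ge2\,|Y|^2/m$ by Lemma \ref{lem:algebra} (iii), the strict inequality \eqref{discriminant} gives $\cQ_3\ge c\,(|C_x|^2+|w|^2)$.
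\end{proof}

\section{Estimates for the auxiliary Dirichlet problem}
\label{sec:dirichlet}

\begin{prop}
\label{prop:existence}
Let $\Om$ be admissible. Then \eqref{pde} has a bounded solution $u\in W^{1,2}_0(\Om)\cap C^2(\overline\Om\setminus\Ga_0)$, with $u<0$ in $\Om$ and $u_\nu>0$ on $\Ga\setminus\Ga_0$. Moreover, there is a constant $c$ such that
\begin{equation}
\label{caccioppoli}
\int_{\Om\cap B_\de}|\na u|^2\,dV\le c\,\de^{N-2}
\end{equation}
for every ball $B_\de\subset M$ of radius $\de\le1$.
\end{prop}

\begin{proof}
The function $a$ is locally $C^{1,1}$. For $s>s_1$, both $\om$ and the bracket in the definition of $f$ are affine in $s$, and $\om'=2g'$. Thus $a'/a=O(s^{-2})$, and $a$ has a positive limit at infinity. The differential of $\xi\mapsto a(|\xi|^2)\,\xi$ has eigenvalues $a$ and $a\,q\,g/\om$, which lie between two positive constants. Also, $\xi\mapsto f(|\xi|^2)$ is globally Lipschitz.

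Since $\Om$ is bounded and $\overline\Om\ne M$, the Sobolev inequality holds in $W^{1,2}_0(\Om)$. Given $v$ in this space and $\lambda\in[0,1]$, let $u\in W^{1,2}_0(\Om)$ be the solution of the strongly monotone equation
$$
\dv[a(|\na u|^2)\na u]=\lambda\,f(|\na v|^2).
$$
The map $(v,\lambda)\mapsto u$ is continuous and compact. A fixed point solves a linear equation $\dv(a\na u)+\lan B,\na u\ran=\lambda N$, where $|B|$ is at most the Lipschitz constant found above. It is therefore uniformly bounded and non-positive, by \cite[Theorem 8.16]{GT}, whose proof only needs the Sobolev inequality. Testing with $u$ then bounds it in $W^{1,2}_0(\Om)$. The Leray--Schauder theorem \cite[Theorem 11.6]{GT} gives a solution for $\lambda=1$.

By \cite[Chapter 4]{LU}, a bounded weak solution of such an equation is locally $C^{1,\alpha}$ and $W^{2,2}$, up to the smooth part of the boundary. Schauder theory then makes it locally $C^{2,\alpha}$. The strict signs follow from the strong maximum principle and Hopf's lemma. To get \eqref{caccioppoli}, we test the equation with $\eta^2u$, where $\eta$ is a standard cut-off function supported in $B_{2\de}$.
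\end{proof}

\section{The sharp inequality and rigidity results}
\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $t_1<t_*$ such that $h(t_1)\le\inf_\Ga H$, and let $u$ be given by Proposition \ref{prop:existence}. On $\Ga\setminus\Ga_0$, the vectors $w$ and $Y$ are tangent. Hence,
\begin{equation}
\label{flux}
\lan X,\nu\ran=\tau-g\,(H-h)\le\tau-\ga\,(H-h)\le T(H).
\end{equation}
The first inequality holds because $g\ne\ga$ only where $t=t_1$, and there $H\ge h$. The second holds because the convex function $T$ lies above its tangent line at $h$.

We now remove the singular set, if there is one. Cover $\Ga_0$ by finitely many balls of radii $\de_i$, with $\sum_i\de_i^{N-4}$ as small as we like. Let $\eta_i$ vanish on the $i$-th ball, equal $1$ outside its double, and satisfy $0\le\eta_i\le1$ and $|\na\eta_i|\le1/\de_i$. Set $\eta=\min_i\eta_i$. Theorem \ref{thm:identity} and \eqref{flux} give
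$$
\int_\Om\eta^2\,(1+\cD)\,dV\le\int_\Ga T(H)\,dS+2\int_\Om\eta\,|\na\eta|\,|X|\,dV.
$$
By Lemma \ref{lem:positive}, $|X|\le c+c\sqrt{g\,\cD}$, and moreover $g\le c\,|\na u|^2$. Thus, by \eqref{caccioppoli}, the last term is at most
$$
\frac12\int_\Om\eta^2\,\cD\,dV+c\sum_i\bigl(\de_i^{N-1}+\de_i^{N-4}\bigr).
$$
By shrinking the cover, we arrive at
$$
|\Om|+\frac12\int_\Om\cD\,dV\le\int_\Ga T(H)\,dS,
$$
which proves \eqref{hk}.

Geodesic balls give equality, by the definition of $T$. Conversely, suppose that equality holds. By Lemma \ref{lem:positive}, we have $|\na u|\le t_1$, $C=0$ and $w=0$ almost everywhere. Then \eqref{pde2} and \eqref{balls} give $g_\nu=\dot\ga$, that is, $|\na u|_\nu=1+\ve\,|\na u|^2$. These relations determine the whole Hessian. By continuity,
\begin{equation}
\label{hessian}
\na^2u=I-\ve\,\bigl(\Pi_{\na u}-2\,\na u\otimes\na u\bigr)\quad\text{in }\Om.
\end{equation}

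The extension of $u$ by zero is Lipschitz on $M$, and it vanishes on $\Ga$. So, in each component $\Om'$ of $\Om$, $u$ has a minimum point $z$. Along a unit speed geodesic from $z$, \eqref{hessian} is an ordinary differential equation for $\na u$ with zero initial value. Its solution is $t(r)$ times the velocity, where $t(r)$ is $\tan r$ or $\tanh r$. The geodesic thus first leaves $\Om'$ at the time $r_0$ given by $u(z)+\int_0^{r_0}t(r)\,dr=0$. This time is the same in all directions, and hence $\Om'=B_{r_0}(z)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rigidity}]
In both cases $\int_\Ga T(H)\,dS\le|\Om|$; in (ii), this follows from the divergence theorem. So equality holds in \eqref{hk}.
\end{proof}

\begin{rem}
{\rm
If $\ve=1$ and $\Ga$ is smooth, \eqref{hk} extends to $H\ge0$. Indeed, nearby inner parallel surfaces have $H>0$, by the Riccati equation. For example, a domain of $\CC P^n$ with smooth minimal boundary satisfies $N\,|\Om|\le\sqrt{N-1}\,|\Ga|$. The ball with $t=t_*$ attains this bound.
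}
\end{rem}

\section{Isoperimetry via the Heintze--Karcher inequality}
\label{sec:iso}

We recall some known facts (see \cite{Mo,Ri}). The function $I$ is continuous. For each volume $v$ there are isoperimetric regions, and they are bounded. Their boundaries are smooth, with constant mean curvature $H$, outside a closed set of dimension at most $N-8$. In particular, they are admissible. By deforming a regular piece of the boundary, one finds a smooth function that touches $I$ from above at $v$, with slope $H$. Bounds for $H$ thus become differential inequalities for $I$, as in \cite{MJ}.

\begin{proof}[Proof of Theorem \ref{thm:profile}]
Take an isoperimetric region of volume $v<v_*$. The number $J'(v)>0$ is the mean curvature of the sphere that encloses the same volume. If $H>0$, Theorem \ref{thm:main} gives
$$
T(H)\ge\frac{v}{I(v)}\ge\frac{v}{J(v)}=T(J'(v)).
$$
Since $T$ is decreasing, $H\le J'(v)$. This is also true if $H\le0$. Hence, the lower right Dini derivative of the continuous function $J-I$ is non-negative, and $J-I$ is non-decreasing.

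If $I(v_0)=J(v_0)$, then $I=J$ on $(0,v_0]$. Any isoperimetric region of volume $v<v_0$ then has $H=J'(v)$, and so it gives equality in \eqref{hk}. Its components are balls with mean curvature $J'(v)$. Each of them has volume $v$, so there is only one.
\end{proof}

In the rest of this section $\ve=-1$, and we recover Kalaj's theorem. We set
$$
Q=p+2m,\qquad k=\frac{Q-2}{2},\qquad 2^*=\frac Qk,\qquad c_0=\frac{p}{4k}\,|\mathbb S^{N-1}|^{2/Q}.
$$
As $r\to\infty$, we have $|\pa B_r|\sim|\mathbb S^{N-1}|\,2^{-Q}e^{Qr}$ and $h-Q\sim2p\,e^{-2r}$. By integrating $(h-Q)\,|\pa B_r|$, we get
\begin{equation}
\label{large-balls}
|\pa B_r|-Q\,|B_r|\sim c_0\,(Q\,|B_r|)^{2/2^*}.
\end{equation}

In horospherical coordinates, $M=\GG\times(0,\infty)$, where $\GG$ is a group of Heisenberg type. The fields $y\,\pa_y$, $y\,X_i$, $y^2Z_\alpha$ are orthonormal, and $dV=y^{-Q-1}dx\,dy$. Here $X_i$, $Z_\alpha$ are left-invariant, and $[X_i,X_j]=2\sum_\alpha U^\alpha_{ij}Z_\alpha$ with orthogonal, skew, anticommuting matrices $U^\alpha$. In this normalization, the sharp Sobolev inequality for the horizontal gradient $\na_\GG=(X_1,\dots,X_p)$ is
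\begin{equation}
\label{sobolev}
\|\na_\GG\varphi\|_2^2\ge2\,k^2c_0\,\|\varphi\|_{2^*}^2.
\end{equation}
It is due to Jerison and Lee \cite{JL} for $\KK=\CC$, and to \cite{IMV,CLZ} in the other cases. A unified statement is \cite[Theorem 1.2]{Ya}, where the Haar measure is $2^{-m}$ times ours.

\begin{lem}[Large volumes]
\label{lem:large}
As $v\to\infty$, it holds that $I(v)-Qv\ge(c_0-o(1))\,(Qv)^{2/2^*}$.
\end{lem}

\begin{proof}
By approximation, it suffices to consider smooth bounded sets $\Om$. Let $\nu_0=-\lan\nu,y\pa_y\ran$ and $\nu'=(\lan\nu,yX_i\ran)_i$. Since $\dv(-y\pa_y)=Q$, we have
$$
D:=|\Ga|-Q\,|\Om|=\int_\Ga(1-\nu_0)\,dS.
$$
Almost every vertical line that meets $\Ga$ does so transversally, at heights $y_1(x)<y_2(x)<\cdots$. There $|\nu_0|\,dS=y^{-Q}dx$, and $\nu_0<0$ at the even crossings. Hence,
$$
Q\,|\Om|\le\int y_1^{-Q}dx,\qquad \int\sum_{i\ge1}y_{2i+1}^{-Q}\,dx\le\int\sum_{i\ge1}y_{2i}^{-Q}\,dx\le\frac D2.
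$$
Fix $\de\in(0,1/2)$. Let $\Ga'$ be the set of first crossings at which $\nu_0\ge1-\de$, and let $\Ga''=\Ga\setminus\Ga'$. Then $|\Ga''|\le D/\de+D$.

Set $\ell=\de^{-1/k}$, and group the intervals $[\ell^i,\ell^{i+1})$, $i\in\mathbb Z$, into blocks of $\lceil1/\de\rceil$ consecutive ones. We can arrange that the points $x$ with $y_1(x)$ in the top interval of a block carry at most a fraction $\de$ of $\int y_1^{-Q}dx$. For each block $[y_-,y_+)$, define
$$
\varphi(x)=k\int_{y_-}^{y_+}\chi_\Om(x,y)\,y^{-k-1}dy\in[0,y_-^{-k}].
$$
If $y_-\le y_1$ and $\ell y_1\le\min\{y_+,y_2\}$, then $\varphi\ge(1-\de)\,y_1^{-k}$. Summing over the blocks, we get
\begin{equation}
\label{lower}
\sum\|\varphi\|_{2^*}^{2^*}\ge(1-\de)^{2^*}\bigl[(1-\de)\,Q\,|\Om|-\ell^QD\bigr].
\end{equation}

By the divergence theorem, $\na_\GG\varphi$ is the projection onto $\GG$ of the measure $-k\,y^{Q/2}\nu'\,dS$ on the part of $\Ga$ in the block. Let $F_1$ and $F_2$ be the contributions of $\Ga'$ and $\Ga''$. Since $|\nu'|^2\le2\,(1-\nu_0)$, we have
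$$
\sum\|F_1\|_2^2\le\frac{2\,k^2D}{1-\de},\qquad \sum y_-^{-Q/2}\,\|F_2\|_1\le c_\de\,D.
$$

To estimate $\|\varphi\|_{2^*}$, we may assume by mollification that $\varphi$, $F_1$, $F_2$ are smooth and compactly supported. Then $\varphi=\varphi_1+\varphi_2$, where $\varphi_i$ is the decaying solution of $\De_\GG\varphi_i=\dv_\GG F_i$. An integration by parts gives $\|\na_\GG\varphi_1\|_2\le\|F_1\|_2$. The function $\varphi_2$ is the convolution of $F_2$ with a kernel homogeneous of degree $1-Q$. By \cite{Fo}, it satisfies $|\{|\varphi_2|>\lambda\}|\le c\,(\|F_2\|_1/\lambda)^{Q'}$, where $Q'=Q/(Q-1)<2^*$. Therefore,
$$
\int_\GG\min\{|\varphi_2|,\,y_-^{-k}\}^{2^*}dx\le c\,\bigl(y_-^{-Q/2}\,\|F_2\|_1\bigr)^{Q'}.
$$
As $\varphi\le|\varphi_1|+\min\{|\varphi_2|,y_-^{-k}\}$, Minkowski's inequality and \eqref{sobolev} yield
$$
\Bigl(\sum\|\varphi\|_{2^*}^{2^*}\Bigr)^{1/2^*}\le\left[\frac{D}{(1-\de)\,c_0}\right]^{1/2}+c_\de\,D^{Q'/2^*}.
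$$
We compare this with \eqref{lower}. Since $1/2^*<Q'/2^*<1/2$, the claim follows by letting first $|\Om|\to\infty$ and then $\de\to0$.
\end{proof}

\begin{cor}[Kalaj \cite{Ka}]
If $\ve=-1$, the isoperimetric regions of $M$ are the geodesic balls.
\end{cor}

\begin{proof}
The radial field $\tau\,\na r$ has divergence $1$ and length less than $1/Q$, so that $v/I(v)<1/Q$. Hence, there are unique numbers $r(v)$ and $\theta(v)$ such that
$$
v=\theta\,|B_r|,\qquad I(v)=\theta\,|\pa B_r|.
$$
For fixed $v$, $\theta$ increases with $I$, and $I\le J$ means that $\theta\le1$. This change of variables satisfies $dI-h\,dv=\dot\tau\,|\pa B_r|\,d\theta$.

An isoperimetric region of volume $v$ has $H\le h$, by Theorem \ref{thm:main} if $H>H_*$, and trivially otherwise. As in the proof of Theorem \ref{thm:profile}, it follows that $\theta$ is non-increasing. By \eqref{large-balls}, $I(v)-Qv\sim\theta^{2/Q}c_0\,(Qv)^{2/2^*}$ as $v\to\infty$. So $\theta\to1$, by Lemma \ref{lem:large}. Thus $\theta\equiv1$, that is, $I=J$. Uniqueness follows from the equality case of \eqref{hk}, as before.
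\end{proof}

\end{document}
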